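# The Patterson–Sullivan measures of one degenerate end can form any Choquet simplex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sullivan and Bishop–Jones proved that a degenerate end of a hyperbolic 3-manifold with bounded geometry carries a unique Patterson–Sullivan measure. Anderson, Falk and Tukia constructed such measures without bounded geometry, but left their ergodicity open. We show that ergodicity fails as strongly as possible. Every metrizable Choquet simplex occurs for a totally degenerate surface group without parabolics. In genus at least four, the groups realizing a given simplex are dense in the boundary of every Bers slice. As a by-product, uniqueness holds on a residual subset of that boundary.

## 1. Introduction

Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be a non-elementary Kleinian group with limit set $\Lambda$ and critical exponent $\delta$. By a *Patterson–Sullivan measure* we mean a finite Borel measure $\mu$ on $\Lambda$ with
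$$\mu(\gamma A)=\int_A|\gamma'|^\delta\,d\mu\qquad(\gamma\in\Gamma).$$
These measures form a lattice cone $\mathcal C(\Gamma)$, whose weak\* compact bases are metrizable Choquet simplices. Its extreme rays consist of the ergodic measures. Two ergodic measures are proportional or mutually singular.

### Previous results

For finitely generated $\Gamma$ the following is known.

* If $\Gamma$ is geometrically finite, $\mathcal C(\Gamma)$ is a single ray (Sullivan [S2]). The same holds if $\Lambda=S^2$, by work of Thurston and Canary [C2] and the tameness theorem.
* Sullivan [S1] proved uniqueness for totally degenerate surface groups with bounded geometry.
* Bishop and Jones [BJ] treated geometrically infinite groups with $\Lambda\ne S^2$ and injectivity radius bounded below. Up to scale there is exactly one ergodic measure for each degenerate end, and these span $\mathcal C(\Gamma)$.
* Anderson, Falk and Tukia [AFT] dropped the injectivity radius bound. They showed that every measure splits into mutually singular measures attached to the ends, but were unable to prove that the pieces are ergodic.

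Landesberg [La] has since reduced the classification of horospherically invariant Radon measures for finitely generated groups to that of ergodic conformal measures. I know of no earlier example of a degenerate end carrying two non-proportional Patterson–Sullivan measures.

### New results

Let $X$ be a closed Riemann surface of genus $g$, with Bers slice $B_X$. Call $\Gamma\in\partial B_X$ *totally degenerate* if it has no parabolics. Then $\mathbb H^3/\Gamma$ has one convex cocompact end and one degenerate end, and $\delta=2$ [C1].

**Theorem A.** *Let $g\ge4$, and let $Q$ be any nonempty metrizable Choquet simplex. There is a dense set of totally degenerate groups $\Gamma\in\partial B_X$ such that $\mathcal C(\Gamma)$ has a base affinely homeomorphic to $Q$ and consists of non-atomic measures.*

*For $g=3$ the same holds when $Q$ is the simplex of probability measures on a totally disconnected compact metric space.*

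So every cone that occurs for any Kleinian group, finitely generated or not, already occurs for a single degenerate end of genus four.

**Corollary B.** *Let $g\ge 4$.*

1. *Every nonempty Polish space is homeomorphic to the space of ergodic Patterson–Sullivan probability measures of a totally degenerate group of genus $g$.*
2. *For some such groups there are uncountably many ergodic probability measures, and they are dense among all Patterson–Sullivan probability measures.*
3. *For some such groups, $\mathrm{PSL}_2(\mathbb C)/\Gamma$ carries uncountably many non-proportional Radon measures that are ergodic and invariant under the horospherical subgroup and also invariant under the frame flow.*

**Corollary C.** *If $g\geq3$, the Patterson–Sullivan measure is unique up to scale for a residual set of groups in $\partial B_X$.*

We do not treat genus two, or conformal dimensions above $\delta$.

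### Method

We build an end whose thick part resembles a graph with very long edges, with Margulis tubes attached along closed paths. On an edge, at scale $y$, the tubes conduct about $(\log y)/y$ along the edge and about $1/y$ to neighbouring edges. The values of a harmonic function on the edges therefore obey a discrete heat equation in the time variable $\log\log y$. By choosing the edge lengths, we make this equation store and average arbitrarily many numbers, although the genus stays fixed.

Section 2 solves the discrete problem, and Section 3 builds the manifold. Sections 4–6 prove that the discrete problem computes $\mathcal C(\Gamma)$ exactly.

The building blocks are Agol's [Ag], and the iterated Dehn filling follows Bonahon–Otal [BO]. The duality between positive and bounded harmonic functions on a parabolic end goes back to Heins [He].

## 2. Schedules

### Definitions

Fix $r\ge2$. Let $\mathcal G$ be the graph with vertices $v_0,v_1,\dots$ and with $r$ edges, coloured by $i\in\mathbb Z/r$, in each *gap* between $v_n$ and $v_{n+1}$. For each colour $i$, choose an infinite set of *$i$-marked* vertices containing $v_0$. The *faces* are the following closed paths:

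* in each gap and for each $i$, the bigon formed by the edges of colours $i$ and $i+1$;
* for each two consecutive $i$-marked vertices, the path from one to the other along colour $i$ and back again.

Each edge is traversed four times by faces. We call these traversals its *sides*.

A *schedule* consists of the markings, an enumeration $e_1,e_2,\dots$ of all edges, and times $s_1\le s_2\le\cdots\to\infty$. We require that $\mathcal G_j=\{v_0\}\cup e_1\cup\dots\cup e_j$ be connected, and say that $e_j$ is *absorbed* at time $s_j$. It is a *tree edge* if it adds a new vertex, and a *chord* otherwise. The schedule is *slow* if
$$s_{j+1}-s_j\ge j^{-2}\quad\text{and}\quad s_j/\log j\to\infty .$$

Let $H_j$ be the finite set of ends of unabsorbed edges that are attached to vertices of $\mathcal G_j$. Given $h\in H_j$ and one of its four sides, follow that face into $\mathcal G_j$ until it first leaves, through some $h'\in H_j$. This defines four neighbours $h'\sim h$, counted with multiplicity. We allow $h'=h$.

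A *run* $z$ starts at some time, with arbitrary real values $z_h$ on the current set $H_j$. Between absorptions it satisfies
$$\dot z_h=\tfrac18\sum_{h'\sim h}(z_{h'}-z_h).\tag{1}$$
When an edge is absorbed, its ends are discarded. If it is a tree edge, all the ends at the new vertex receive the value of its old end.

Runs that eventually agree are identified, so runs form a vector space. The maximum of a run is non-increasing in time. Put
$$\lambda(z)=\lim_{s\to\infty}\max_h z_h(s).$$
The *state space* $\Sigma$ of the schedule is the set of linear functionals on runs that are bounded above by $\lambda$, with the topology of pointwise convergence.

For a compact convex set $Q$, let $A(Q)$ be the space of continuous affine functions with the supremum norm.

**Lemma 1.** *Suppose $z\mapsto\hat z\in A(Q)$ is linear, has dense image, and satisfies $\max\hat z=\lambda(z)$. Then $Q$ is affinely homeomorphic to $\Sigma$.*

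*Proof.* An element of $\Sigma$ factors through $\hat z$ and extends uniquely to a functional on $A(Q)$ bounded above by the maximum. Such functionals are exactly the evaluations at points of $Q$. ∎

### Realizing a simplex

**Proposition 2.** *Let $\beta>0$ and $r\ge3$. Every metrizable Choquet simplex $Q$ is the state space of a slow schedule with $\exp\exp s_j\in\beta\mathbb N$ for all $j$. For $r=2$ this holds for the simplices in the last sentence of Theorem A.*

*Proof.* By Lazar–Lindenstrauss [LL], $Q$ is an inverse limit of finite-dimensional simplices under affine surjections. So there are stochastic matrices $A_n:\mathbb R^{d_n}\to\mathbb R^{d_{n+1}}$ and linear maps $\iota_n:\mathbb R^{d_n}\to A(Q)$ such that
$$\iota_{n+1}A_n=\iota_n,\qquad \max\iota_nx=\max_l x_l,$$
and the union of the images is dense. Starting with a point and repeating terms, we may assume $d_n\le n$. We build a schedule whose $n$th stage approximately applies $A_n$. At first we allow simultaneous absorptions.

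*Stacks.* Suppose $v_n$ is the last vertex reached. The *head* consists of the $r$ ends at $v_n$ of the edges to $v_{n+1}$. Unabsorbed edges in earlier gaps are *tokens*. The tokens of colour $i$, in order, form *stack $i$*.

Between operations there will be at most one token in each gap. We will $i$-mark a new vertex only when stack $i$ is empty. The neighbour relation is then as follows.

* The head end of colour $i$ is adjacent to the head ends of colours $i\pm1$, and twice to the upper end of the top token of stack $i$.
* The two ends of a token are twice adjacent to each other.
* The lower end of a token is twice adjacent to the upper end of the token beneath it.

Where a token is missing, the end is adjacent to itself instead. Thus the neighbour graph is a cycle with $r$ paths attached.

Two operations take no time. We can *delete* any token by absorbing it. We can also *advance through colour $i$*: absorb the head edge of colour $i$, and then all the other edges of that gap except possibly one. After advancing, the head is constant, equal to its former value at colour $i$. If the head was already constant, the edge left out is a token with that value at both ends. So we can *push* the head value onto any stack.

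*Mixing.* We organize the stacks into long *blocks* of consecutive tokens. Fix $m\in\mathbb N$. A *mixing step* for stack $i$, of duration $\tau\le1$, starts with a constant head and does the following:

1. Push $m$ auxiliary tokens onto every other stack.
2. Wait for time $\tau$.
3. Advance through colour $i$.
4. Delete the auxiliary tokens, and $m$ tokens at each end of every block.

Equation (1) is generated by a random walk with jump rate $1/2$. It makes at least $m$ jumps in time $\tau$ with probability at most $2^{-m}$. Hence, if $|z|\le1$:

(i) Each surviving value in a block is within $O(2^{-m})$ of the convex hull of that block's previous values.

(ii) If the head had value $y$ and the top block of stack $i$ had constant value $x$, the new head value is $(1-\theta(\tau))y+\theta(\tau)x+O(2^{-m})$.

Here $\theta(\tau)$ is the probability that the walk on the cycle with $r$ infinite paths, started at vertex $i$ of the cycle, is in path $i$ at time $\tau$. It is continuous, $\theta(0)=0$, and $\theta(1)\ge e^{-1/2}/4$.

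All our operations are linear and do not increase the supremum norm, so errors add. In stage $n$ take $m=2n$. For any prescribed $\theta\in[0,1]$, we can then replace $y$ by $(1-\theta)y+\theta x$, with error $O(n4^{-n})$, using $O(n)$ mixing steps. With $\theta=1$ this reads a block into the head. Reading a block, pushing a new block, and deleting the old one *moves* a block between stacks.

*Stage $n$.* The stage starts with $d_n$ blocks on stack 1, with values $x_1,\dots,x_{d_n}$, and with the other stacks empty.

To compute a convex combination $\sum p_lx_l$, first push a working block onto stack 3. Move the blocks one at a time from stack 1 to stack 2. After each move, mix the head with the working block to obtain the weighted average of the values moved so far, and replace the working block by this average. (While the total weight is zero, any value will do.) Finally, move the blocks back to stack 1.

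Do this for each row of $A_n$, leaving the results on stack 3. Delete stack 1, advance, and mark the new vertex with every colour except 3. Move the results to stack 1, advance, and mark the new vertex with colour 3.

The stage uses $O(n^3)$ mixing steps and has total error $O(n^34^{-n})$. Every block is deleted by the end of the next stage, so blocks of length $Cn^4$ suffice. Hence every edge is eventually absorbed. Stage $n$ has polynomially many absorptions and lasts at least one unit of time, so $s_j/\log j\to\infty$.

Now adjust $s_1$, and lengthen each interval $s_{j+1}-s_j$ by an amount between $j^{-2}$ and $O(j^{-2})$, so that all $\exp\exp s_j$ lie in $\beta\mathbb N$. The schedule is now slow. The additional errors are summable, so stage $n$ has error at most $\epsilon_n$, where $\sum\epsilon_n<\infty$.

*The state space.* Let $z$ be any run with $|z|\le1$, and let $x^{(n)}$ be its vector of block averages at the start of stage $n$. Those blocks were all created in stage $n-1$. By (i), the run is within $O(\epsilon_{n-1})$ of $x^{(n)}$ on the blocks, and the head is equally close to the value of the top block. Therefore
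$$x^{(n+1)}=A_nx^{(n)}+O(\epsilon_{n-1}+\epsilon_n).$$
So $\hat z=\lim\iota_nx^{(n)}$ exists, is linear in $z$, and has $\max\hat z=\lambda(z)$. A run started at a late stage $n$ with block values $A_{n-1}\cdots A_lx$ has $\hat z$ arbitrarily close to $\iota_lx$. Lemma 1 applies.

Finally let $r=2$. A totally disconnected compact metric space is an inverse limit of finite ordered sets under monotone surjections. The matrices $A_n$ then only repeat coordinates, in order. A stage moves the blocks to stack 2 with the required repetitions, marks colour 1, moves them back, and marks colour 2. The rest of the proof is unchanged. ∎

## 3. The manifold of a schedule

### A cusped model

Let $S$ be a closed surface of genus $g=r+1$, viewed as a cyclic chain of $r$ two-holed tori. The $i$th torus is bounded by curves $c_{i-1},c_i$, and is cut into two pairs of pants by nonseparating curves $a_i,\alpha_i$. These curves form a pants decomposition $P$. Each of them lies between two distinct pairs of pants.

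Agol [Ag, §2] associates a hyperbolic piece to each elementary move between pants decompositions. It is the product of the supporting subsurface with an interval. The old curve is cusped at the bottom, the new curve at the top, and the boundary curves along the sides. Its boundary consists of totally geodesic thrice-punctured spheres, so these pieces can be glued isometrically.

For $\gamma\in P$, fix an elementary move $\gamma\to\gamma'$, and let $B(\gamma)$ be the union of the pieces for $\gamma\to\gamma'\to\gamma$. It has four lateral cusps. The hyperelliptic involutions of the four-holed sphere permute them transitively, and are isometries by Mostow rigidity. Choose every cusp neighbourhood so that the curve coming from $S$ has the same small length on its boundary. The four lateral annuli of each $B(\alpha_i)$ then have a common width $\beta$.

Fix a slow schedule with $\ell_j:=\exp\exp s_j\in\beta\mathbb N$, and give $e_j$ length $\ell_j$. Associate words to the parts of $\mathcal G$ as follows:

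* to a vertex, the word $c_1\cdots c_r\,\alpha_1\cdots\alpha_r$, followed by $a_i$ for each colour $i$ marking that vertex;
* to an edge of colour $i$ and length $\ell$, the word $\alpha_i^{\ell/\beta}$.

Start with any maximally cusped group $\Gamma_*\in\partial B_X$. Cut its manifold along the totally geodesic pants at the top of the convex core, and along a smooth strictly convex surface in the end facing $X$. Keep the middle part. The pants graph is connected, so after attaching finitely many pieces the top pants decomposition is $P$. Now attach the pieces $B(\gamma)$ spelled by $v_0$, the edges of the first gap, $v_1$, the edges of the next gap, and so on. Call the result $N$.

Every letter occurs infinitely often, so all cusps of $N$ have rank two. On a cusp $T$ use coordinates $(x,y,t)$, $t\ge1$, with metric $(dx^2+dy^2+dt^2)/t^2$. The $x$-direction is that of the curve from $S$, and $y$ is defined modulo a number $L_T$. The larger neighbourhoods $t\ge1/2$ may be assumed embedded and disjoint.

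The cusps between consecutive letters $c_i$, or between consecutive letters $a_i$, correspond exactly to the faces. We call them *long*. For a long cusp there is a map
$$\pi_T:\mathbb R/L_T\mathbb Z\to\mathcal G$$
that runs around the face at unit speed, pausing for a bounded time at each vertex. All other cusps have bounded size, and we call them *short*.

The complement of the cusps is divided into compact connected *cells* $b$: one for each vertex, and one for each letter of an edge word. Everything below the word of $v_0$ is included in its cell $b_0$. There are finitely many isometry types of cells. Choose a corresponding point $p_b\in\mathcal G$ for each cell.

### Filling the cusps

**Lemma 3.** *Choose heights $t_T\geq 2$, and let $N'$ be $N$ with the sets $\{t>t_T\}$ removed. Let $\varepsilon$ be any positive continuous function on $N'$. There is a totally degenerate $\Gamma\in\partial B_X$, arbitrarily close to $\Gamma_*$, and an embedding $N'\subset M=\mathbb H^3/\Gamma$ with pointwise metric distortion at most $1+\varepsilon$. The complement of $N'$ consists of a convex cocompact funnel and one solid torus for each cusp.*

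*Proof.* We use the Dehn filling theorem for tame manifolds [FPS]. Sufficiently long fillings of a rank-two cusp are hyperbolic with the same end invariants. As the slope length tends to infinity, arbitrarily large thick parts of the original manifold are included with bilipschitz constant tending to 1. The fillings thus converge geometrically, and the convergence may be taken smooth on compact sets.

Attach Agol's pieces one at a time, keeping the end facing $X$. Inductively we have a geometrically finite surface group with bottom invariant $X$ and maximally cusped top, cut along its top pants. Attaching the next piece creates one rank-two cusp. Fill it with slope meridian $+\,q\cdot$longitude. This surgery is a power of a Dehn twist along a level curve, so the result is again a surface group of the same kind.

For large $q$, the metric changes arbitrarily little, in any $C^k$ norm, on any prescribed compact set. Thrice-punctured sphere groups are rigid. After a small isotopy we may therefore assume that the metric is unchanged near the top pants, and attach the next piece as in $N$.

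At step $n$, take the compact set to contain the part of $N'$ built so far and all the earlier solid tori. Make the changes summable in $C^n$, and small enough to respect $\varepsilon$ and the strict convexity of the bottom surface. The limit is a complete hyperbolic metric on $S\times[0,\infty)$ with strictly convex boundary. It extends to a complete manifold $M$ by adding a funnel [CEG].

The injectivity radius is bounded below on the cells, and the filled cusps are compact and disjoint. So $M$ has no cusps. It has essential loops of bounded length leaving every compact set, so it is not quasi-Fuchsian. The approximating groups lie in $\overline{B_X}$ [Ab], and their holonomies converge to that of $M$. The metric on a compact core of $\mathbb H^3/\Gamma_*$ has changed arbitrarily little, so $\Gamma$ is arbitrarily close to $\Gamma_*$. ∎

A *tube*, also denoted $T$, is the set $1\le t\le t_T$ together with its solid torus. We always take $t_T\ge L_T+10$ and $\varepsilon\le1$. Implied constants below may depend on $N$, but not on these choices. The next three sections prove:

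**Theorem 4.** *If the $t_T$ are large enough and $\varepsilon$ is small enough, then $\mathcal C(\Gamma)$ has a base affinely homeomorphic to the state space of the schedule.*

## 4. Potential theory on $M$

### The graph

Let $d(p)$ be the distance from $v_0$ in $\mathcal G$, and put $d_b=\max(d(p_b),3)$. *Shell $k$* is the set $e^k\le d<e^{k+1}$.

Slowness implies that $\log\ell_j$ grows faster than any power of $j$, and that $\ell_{j+1}/\ell_j\ge\exp\sqrt{\log\ell_j}$ for large $j$. This has the following consequences.

* A vertex added by $e_j$ has $d\asymp\ell_j$. In particular, each shell contains $O(1)$ vertices.
* A point at distance $y$ along an edge from its endpoint $v$ has $d\asymp y+d(v)$, if $v$ is the old end of a tree edge or the nearer end of a chord.
* The ball $\{d\le e^{k+2}\}$ meets $O(k^{0.1})$ edges and has total length $O(k^{0.1}e^k)$.

### Green functions

Write $D(f,f')=\int_M\nabla f\cdot\nabla f'$ and $D(f)=D(f,f)$. Let $\mathcal D$ be the completion of $C_c^\infty(M)$ in this norm. Let $m_b$ be normalized volume on the cell $b$. The Poincaré, trace and Harnack inequalities hold uniformly on and near the cells.

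**Lemma 5.** *If $b,b'$ lie on one closed edge, at distance at most $Y\ge3$ along it, then*
$$|m_b\eta-m_{b'}\eta|^2\lesssim\frac{Y}{\log Y}D(\eta).$$
*Moreover, $|m_b\eta|^2\lesssim (d_b/\log d_b)D(\eta)$ for $\eta\in\mathcal D$.*

*Proof.* We may assume that $Y$ is the actual distance and is large. Work in a tube along the edge, and average $\eta$ over $x$. The energy in the $(y,t)$-plane has weight $1/t$. So for adjacent squares of side $\asymp\tau$ at height $\asymp\tau$, the squared difference of the averages is at most $C\tau$ times their energy.

Join $b$ to $b'$ by going up through dyadic squares to height $\tau$, across $O(Y/\tau)$ squares, and down again. Cauchy–Schwarz gives
$$|m_b\eta-m_{b'}\eta|^2\lesssim\tau D(\eta)+Y\int_{T\cap\{\tau\le t\le2\tau\}}|\nabla\eta|^2 .$$
Averaging over the dyadic $\tau\in[1,\sqrt Y]$ proves the first claim.

The area element grows exponentially along the normal geodesics of the funnel, so $|m_{b_0}\eta|^2\lesssim D(\eta)$ on $\mathcal D$. Join $b_0$ to $b$ by tree edges and one final edge segment. The lengths of the tree edges grow at least geometrically, so the second claim follows. ∎

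Let $G$ be the Green operator of $M$, and put $G_b=Gm_b$. If $I$ is a finite union of cells, let $G_b^I$ be the corresponding potential with zero boundary values on $I$. Thus $0\le G^I_b\le G_b$, and for bounded continuous $F\in\mathcal D$,
$$m_bF=D(F,G_b^I)+\int_I F\,d\omega_b .\tag{2}$$
Here $\omega_b$ is the balayage of $m_b$ onto $I$, and has mass at most 1. We allow $I=\emptyset$, and call all the functions $G_b^I$ *test potentials*.

**Lemma 6.** *Every test potential $\eta=G^I_b$ satisfies*
$$\sup_{b'}\eta\lesssim \frac{d_{b'}}{\log d_{b'}},\qquad \int_{\{\eta<\tau\}}|\nabla\eta|^2\le\tau\quad(\tau>0).\tag{3}$$
*If $b'$ is within distance $Y\ge3$, along an edge, of a cell of $I$, then $m_{b'}\eta\lesssim Y/\log Y$.*

*Proof.* The number $D(G_{b'}^I)=m_{b'}G_{b'}^I$ is the best constant in $|m_{b'}f|^2\le CD(f)$ for $f\in\mathcal D$ vanishing on $I$. Lemma 5 bounds it.

The function $G^I_{b'}$ attains its supremum on $b'$, and its Laplacian is bounded below. The local estimate for subsolutions and the Poincaré inequality give $\sup G_{b'}^I\lesssim1+D(G_{b'}^I)$. Since $m_{b'}G_b^I=m_bG_{b'}^I$, we obtain both bounds for the mean of $\eta$ on $b'$. Harnack's inequality for $G_b$, whose Laplacian is bounded, gives the pointwise bound.

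Finally, $D(\eta,\min(\eta,\tau))=m_b\min(\eta,\tau)\le\tau$. ∎

In particular, on the union of the cells of shell $k$, both the supremum and the energy of a test potential are $O(e^k/k)$. By the maximum principle, its supremum and energy on a tube $T$ are bounded by a constant $C_T$ independent of the filling.

### Extending functions from the graph

Put
$$P_t(y)=\frac{t^2}{2(t^2+y^2)^{3/2}},\qquad \kappa(y)=\partial_tP_t(y)\big|_{t=1}=\frac{y^2-\frac12}{(1+y^2)^{5/2}}.$$
The function $P_t$ is the hyperbolic Poisson kernel integrated over $x$, so $P_t*f$ is harmonic in a cusp. Also $\int\kappa=0$, and $\kappa(y)=|y|^{-3}+O(|y|^{-5})$ at infinity.

Fix a smooth function $\chi:M\to[0,1]$ that equals 1 outside the funnel and vanishes far out in it. For a bounded Lipschitz function $w$ on $\mathcal G$, define $\tilde w$ on $M$ as follows.

* On a long tube, let $f_T=w\circ\pi_T$, with mean $\bar f_T$. Put $\tilde w=\bar f_T+\zeta(t/t_T)(P_t*f_T-\bar f_T)$, where $\zeta$ is a fixed cutoff equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$. On the solid torus put $\tilde w=\bar f_T$.
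* On a short tube, use the constant $w(p_b)$ for an adjacent cell $b$.
* On the cells, patch the constants $w(p_b)$ by a uniform partition of unity. Across each collar $\frac12\le t\le1$, interpolate linearly to the values prescribed at $t=1$.
* On the funnel, use $w(v_0)\chi$.

This extension is linear and preserves positivity. With $C$ a fixed large constant, set
$$q_b=\inf_{a\ge C}\Big(\mathrm{Lip}\big(w|_{B(p_b,a)}\big)+\|w\|_\infty a^{-2}\Big).$$
The kernels $P_1,P_1',\kappa$ are $O((1+|y|)^{-3})$. Hence
$$|\tilde w-w(p_b)|+|\nabla\tilde w|\lesssim q_b\ \text{ on }b,\qquad|\kappa*f_T|\lesssim q_b\ \text{ on }b\cap\partial T.\tag{4}$$

For cells $b$ and long tubes $T$, define
$$E_b(\eta)=\int_b\nabla\tilde w\cdot\nabla\eta-\sum_T\int_{b\cap\partial T}\eta\,(\kappa*f_T)\,dx\,dy,$$
$$E_T(\eta)=\int_T\nabla\tilde w\cdot\nabla\eta+\int_{\partial T}\eta\,(\kappa*f_T)\,dx\,dy.$$
Then
$$D(\tilde w,\eta)=\sum_bE_b(\eta)+\sum_TE_T(\eta).\tag{5}$$
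We use (5) only when $\eta$ is a test potential, one of the two functions vanishes on the funnel, $D(\tilde w)<\infty$, and $\sum_T\int_{\partial T}|\kappa*f_T|<\infty$. All the sums then converge absolutely.

Replace $\eta$ by its mean in the boundary integrals. By (4) and the trace inequality, for $\eta\ge 0$,
$$|E_b(\eta)|\lesssim q_b\|\nabla\eta\|_{L^2(b)}+|\rho_b|\,m_b\eta,\qquad \rho_b:=\sum_T\int_{b\cap\partial T}\kappa*f_T\,dx\,dy.\tag{6}$$

**Choice of the filling.** In the metric of $N$, Green's formula gives $E_T(\eta)=-\int_T\eta\,\Delta\tilde w$, and the integrand is supported in $t_T/2\le t\le t_T$. The Fourier transform of $P_t$ is $p(t\xi)$, where $p$ and $p'$ are bounded and decay exponentially. Since $f_T$ is periodic, $\int_T|\Delta\tilde w|$ tends to zero as $t_T\to\infty$, uniformly for $\|w\|_\infty\le1$.

Passing to the metric of $M$ adds an error of at most $C_T'\|w\|_\infty\sup_T\varepsilon$. Enumerate the long tubes as $T_1,T_2,\dots$. Choose first the heights and then $\varepsilon$ so that
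$$|E_{T_n}(\eta)|\le2^{-n}\|w\|_\infty\quad\text{for all $w$ and all test potentials }\eta.\tag{7}$$
This fixes $M$.

**Lemma 7.** *Suppose $|w|\le1$, $|w'|\lesssim1/d$, and $w=0$ on $\{d\le R\}$, with $R$ large. Then $D(\tilde w)\lesssim(\log R)^{1.1}/R$.*

*Proof.* On the cells, use (4) with $q_b\lesssim1/\max(d_b,R)$.

In a long tube, a Fourier mode $\xi\ne0$ contributes, per unit of squared $L^2$ norm, at most a constant times
$$\xi^2\int_1^\infty(p^2+p'^2)(t\xi)\,\frac{dt}t+t_T^{-2}\lesssim\min\big(1,\ \xi^2\log(2+1/|\xi|)\big).$$
Here we used $t_T\ge L_T$. By Plancherel, the energy in the tube is at most a constant times
$$\int_0^{L_T}\!\!\int_{\mathbb R}\frac{|f_T(y+\tau)-f_T(y)|^2}{(1+|\tau|)^3}\,d\tau\,dy.$$
By symmetry we may restrict to those $y$ lying over $\{d>R\}$. Over shell $k$ the inner integral is $O(ke^{-2k})$. Now sum over the shells. ∎

Let $\psi_R$ be the function of $d$ that is 0 for $d\le R/200$, is 1 for $d\ge R/100$, and is linear in between. Then $\chi-\tilde\psi_R$ has compact support, and $D(\tilde\psi_R)\to0$. Using these cutoffs, we see that $\chi\in\mathcal D$, and that every bounded function of finite energy vanishing on the funnel belongs to $\mathcal D$.

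### The base of the cone

The Poisson integral identifies $2$-conformal measures with nonnegative harmonic functions on $M$. Weak\* convergence corresponds to locally uniform convergence. A measure lies on $\Lambda$ exactly when its function tends to zero at infinity in the funnel. We identify $\mathcal C(\Gamma)$ with these functions, and put
$$\Phi(u)=-\int u\,\Delta\chi,\qquad K=\{u\in\mathcal C(\Gamma):\Phi(u)=1\}.$$
Let $K_\infty$ be the set of subsequential limits of $G_b$ as $d_b\to\infty$.

**Lemma 8.** *$K$ is a compact base of $\mathcal C(\Gamma)$, and is the closed convex hull of $K_\infty$.*

*Proof.* By (3), the $G_b$ are locally uniformly bounded. In the funnel they are bounded by a fixed multiple of a Green function $G(o,\cdot)$, which tends to zero there. Also $\Phi(G_b)=m_b\chi=1$. So $K_\infty$ is a nonempty compact subset of $K$.

Let $u\in\mathcal C(\Gamma)$. Exhaust $M$ by smooth domains $U_n$, each the union of the funnel and a relatively compact set. The balayage of $u$ on $\overline{U_n}$ is dominated by a multiple of $G(o,\cdot)$. It is therefore a potential $G\nu_n$, with $\nu_n$ supported on $\partial U_n$, and it equals $u$ on $U_n$.

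For large $n$ we have $\Phi(u)=\int\chi\,d\nu_n=\nu_n(M)$. So $\Phi$ is strictly positive on nonzero elements of the cone, and $K$ is a compact base.

Now let $u\in K$, $\varphi\in C_c^\infty(M)$ and $v=G\varphi$. The function $v$ has finite energy and is harmonic outside a compact set. Its oscillation on $b$ thus tends to zero as $d_b\to\infty$. Using the maximum principle in the tubes,
$$\int u\varphi=\lim_n\int v\,d\nu_n\le\limsup_{d_b\to\infty}m_bv=\max_{u'\in K_\infty}\int u'\varphi.$$
The Hahn–Banach theorem finishes the proof. ∎

## 5. Runs give almost harmonic functions

Write $\sigma(y)=\log\log y$. Call a large number $R$ *regular* if no $\ell_j$ is within a factor $(\log R)^3$ of it. There are arbitrarily large regular numbers.

Let $R$ be regular, and let $z$ be a run defined from time $\sigma(R)$ on, with $|z|\le1$. Put $Z_h(y)=z_h(\sigma(y))$ during the lifetime of $h$ in this run, and extend $Z_h$ as a constant to smaller $y$.

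On an edge of length $\ell>R$, let $y$ be the distance from its end $h$. Set
$$w=\begin{cases}Z_h(y)&\text{on a tree edge with old end }h,\\[2pt](1-y/\ell)\,Z_h(y)+(y/\ell)\,Z_{\bar h}(\ell-y)&\text{on a chord with ends }h,\bar h.\end{cases}$$
Multiply this by $\psi_R$, and put $w=0$ on the shorter edges. The rule for new vertices makes $w$ continuous. Changing $R$ changes $w$ only on a bounded set.

Far out, the values of $w$ are averages of late values of $z$. Conversely, at a large regular distance $y$ along a current end $h$, we have $w=z_h(\sigma(y))+o(1)$. Hence
$$\limsup_{d(p)\to\infty}w(p)=\lambda(z).\tag{8}$$

**Proposition 9.** *There is a function $\epsilon(R')\to0$ as $R'\to\infty$, independent of $R$ and $z$, such that for all $R'\ge R$ and all test potentials $\eta$,*
$$\sum_{d_b>R'}|E_b(\eta)|+\sum_{T\text{ adjacent to such a cell}}|E_T(\eta)|\le\epsilon(R').$$

*Proof.* Each tube meets finitely many cells, so (7) handles the second sum. We estimate the first sum shell by shell. The cutoff $\psi_R$ equals 1 near all the shells in question.

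*Step 1: a bound for every shell.* Between absorptions, the first three derivatives of $z_h$ are bounded. Where $Z_h$ is not constant, its argument exceeds a fixed multiple of the distance from $v_0$ to the vertex of $h$. On shells $k-1,k,k+1$ we therefore have
$$|w'|\lesssim e^{-k},\qquad |w''|\lesssim k^{-1}e^{-2k},$$
apart from jumps of the first derivative.

The derivatives $f_T'$ jump in two ways. First, they jump where the argument of some $Z_h$ equals $R$ or an $\ell_j$. In these shells this happens $O(1)$ times on each of $O(k^{0.1})$ edges, and each jump is $O(k^{-1}e^{-k})$.

Second, they jump at the $O(1)$ vertices. If a vertex was added by $e_j$, all slopes at it are
$$O\big(1/(\ell_j\log\ell_j)+1/\ell_{j+1}\big)=O(k^{-1}e^{-k}).$$
So the total variation of all the $f_T'$ over these shells is $O(k^{-0.9}e^{-k})$.

The kernel $\kappa$ is even and has integral zero. Taylor's formula gives, for $y$ over shell $k$,
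$$|\kappa*f_T(y)|\lesssim e^{-2k}+\int_{|\tau|\le e^k/4}\frac{|f_T''|(y+d\tau)}{1+|\tau|}.$$
Integrating over the shell,
$$\sum_{b\text{ in shell }k}\ \sum_T\int_{b\cap\partial T}|\kappa*f_T|\lesssim k^{0.1}e^{-k}.\tag{9}$$
Also $\sum q_b^2\lesssim k^{0.1}e^{-k}$ over the shell. By (3), (6) and Cauchy–Schwarz,
$$\sum_{b\text{ in shell }k}|E_b(\eta)|\lesssim\Big(k^{0.1}e^{-k}\cdot\frac{e^k}k\Big)^{1/2}+k^{0.1}e^{-k}\cdot\frac{e^k}{k}\lesssim k^{-0.45}.\tag{10}$$

*Step 2: cancellation in most shells.* Suppose that $e^k$ is regular and $e^k\ge k^3R$. Say $\ell_j<e^k<\ell_{j+1}$. A point of shell $k$ lies at distance $y\asymp e^k$ along some $h\in H_j$, on an edge of length at least $k^3e^k$.

Fix one of its four sides, leading to the neighbour $h'$. Let $f$ be the function on that face, parametrized for positive arguments by the distance along $h$. Below, $z$ and $\dot z$ are evaluated at $\sigma(y)$. We have
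$$f''(y)=-\frac{\dot z_h}{y^2\log y}+O\Big(\frac1{k^2y^2}\Big),\qquad |f'''|\lesssim\frac1{ky^3}\ \text{ on }[y/2,3y/2].$$
Since $\int_0^{y/2}\tau^2\kappa(\tau)\,d\tau=\log y+O(1)$, it follows that
$$\int_{|\tau|\le y/2}\kappa(\tau)\big(f(y+\tau)-f(y)\big)\,d\tau=-\frac{\dot z_h}{y^2}+O\Big(\frac1{ky^2}\Big).\tag{11}$$

The part of the face between $h$ and $h'$ has length $O(\ell_j)=O(y/k^3)$. Hence
$$f=z_h+O\Big(\frac{\log k}k\Big)\ \text{ on }[y/k,\,ky],\qquad f=z_{h'}+O\Big(\frac{\log k}k\Big)\ \text{ on }[-ky,\,-y/k].$$
The kernel centred at $y$ gives the second interval mass $(1+O(1/k))/(2y^2)$. It gives the complement of the two intervals mass $O(1/(ky^2))$. Therefore
$$\int_{|\tau|>y/2}\kappa(\tau)\big(f(y+\tau)-f(y)\big)\,d\tau=\frac{z_{h'}-z_h}{2y^2}+O\Big(\frac{\log k}{ky^2}\Big).\tag{12}$$

Add (11) and (12) over the four sides. The main term is
$$y^{-2}\Big(-4\dot z_h+\tfrac12\sum_{h'\sim h}(z_{h'}-z_h)\Big),$$
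which vanishes by (1). So $|\rho_b|\lesssim e^{-2k}(\log k)/k$. In this shell we also have $q_b\lesssim e^{-k}/k$. Now (3) and (6) give
$$\sum_{b\text{ in shell }k}|E_b(\eta)|\lesssim k^{-1.45}+k^{-1.9}\log k.\tag{13}$$

*Step 3: summation.* The bound (13) is summable in $k$. Each $\ell_j$ excludes $O(\log\log\ell_j)$ shells from Step 2, and $R$ excludes $O(\log\log R)$ shells. For these we use (10). Slowness gives
$$\sum_j(\log\ell_j)^{-0.45}\log\log\ell_j<\infty.$$
The shells excluded by $R$ that reach beyond $R'$ contribute $O((\log R')^{-0.45}\log\log R')$. ∎

## 6. Proof of Theorem 4

We verify the hypotheses of Lemma 1 for $K$.

### Runs define affine functions

Given a run $z$, scaled so that $|z|\le 1$, form $w$ as in Section 5. For $u\in K$ set
$$\hat z(u)=\sum_bE_b(u)+\sum_TE_T(u).$$
Each term is linear and continuous in $u$. The bound in Proposition 9 passes to limits and convex combinations. By Lemma 8, the series converges uniformly on $K$, so $\hat z\in A(K)$.

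Lemma 7 gives $\tilde w\in\mathcal D$, and (9) justifies (5). If $G_{b_n}\to u\in K_\infty$, then
$$w(p_{b_n})+o(1)=m_{b_n}\tilde w=D(\tilde w,G_{b_n})\longrightarrow\hat z(u).\tag{14}$$
Thus $\hat z$ is independent of $R$ and linear in $z$. By (8) and Lemma 8, $\max_K\hat z=\lambda(z)$.

### These functions are dense

The functions $u\mapsto\int u\varphi$, for $\varphi\in C_c^\infty(M)$, form a linear space that separates the points of $K$ and contains the constant $\Phi$. They are therefore dense in $A(K)$, and it suffices to approximate each of them.

Put $v=G\varphi$, scaled so that $|v|\le1$. Take a large regular $R$, say $\ell_j<R<\ell_{j+1}$, and set $k=\log R$ and $Y=R/k^2$. Let $I$ be the union of the cells with $d_b\le R$. Let $I'\subset I$ be the union of those with $d_b\ge R-3Y$.

For $h\in H_j$, let $b_h$ be the last cell of $I$ along $h$. Start a run at time $\sigma(R)$ with $z_h=m_{b_h}v$, and put $F=v-\tilde w$. We claim that
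$$\limsup_{d_b\to\infty}|m_bF|=o(1)\qquad(R\to\infty).\tag{15}$$
By (14) and Lemma 8, this gives the required uniform approximation on $K$.

We use (2) with $\eta=G_b^I$. This function vanishes on $I$, on the funnel, and on every tube surrounded by $I$. For large $R$ it thus vanishes on the support of $\varphi$, so $D(v,\eta)=0$. Proposition 9 gives $|D(\tilde w,\eta)|\le\epsilon(R)$. Since $|F|\le2$, it remains to show that $F$ is small on $I'$ and that $\omega_b(I\setminus I')$ is small.

*The function $F$ is small on $I'$.* For large $R$, the function $\tilde\psi_R$ vanishes on the support of $\varphi$. So $D(v,\tilde\psi_R^2v)=0$, and Lemma 7 yields
$$\int\tilde\psi_R^2\,|\nabla v|^2\le4D(\tilde\psi_R)\lesssim k^{1.1}/R.$$
On $I'$ we have $\tilde\psi_R\ge1/2$. A cell $b'\subset I'$ along $h$ is joined to $b_h$ by $O(Y)$ cells of $I'$. Hence
$$|m_{b'}v-m_{b_h}v|^2\lesssim Yk^{1.1}/R=k^{-0.9}.$$
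The oscillation of $v$ on $b'$ is $o(1)$. By construction, $\tilde w=m_{b_h}v+o(1)$ on $b'$. So $\sup_{I'}|F|=o(1)$.

*The measure of $I\setminus I'$ is small.* Let $\psi$ be the function of $d$ that is 1 for $d\le R-2Y$, is 0 for $d\ge R-Y$, and is linear in between. Then $\tilde\psi$ is nonnegative, has compact support, and is at least $1/2$ on $I\setminus I'$. For $b$ outside its support, (2) gives
$$\omega_b(I\setminus I')\le2\,|D(\tilde\psi,\eta)|.$$

Apply (5) and (6) to $\psi$. Only cells $b'$ outside $I$, and tubes adjacent to them, contribute. There are four kinds of terms.

* The tube terms sum to $o(1)$, by (7).
* Outside $I$ we have $q_{b'}\lesssim k^4d_{b'}^{-2}$. By (3), the gradient terms in (6) sum to $O(k^5/R)$.
* If $d_{b'}=R+a$ with $0<a\le R$, then $|\rho_{b'}|\lesssim(a+Y)^{-2}$. Lemma 6 gives $m_{b'}\eta\lesssim(a+Y)/k$. These terms sum to at most a constant times
$$k^{0.1}\int_0^R\frac{da}{k(a+Y)}\lesssim k^{-0.9}\log k.$$
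* Consider the cells with $d_{b'}>2R$ in shell $n$. The faces have total length $O(k^{0.1}R)$ over the support of $\psi$. Since $|\kappa(\tau)|\lesssim|\tau|^{-3}$, Fubini's theorem gives $\sum|\rho_{b'}|\lesssim k^{0.1}Re^{-2n}$. Multiplying by $e^n/n$ and summing over $n$ gives $O(k^{-0.9})$.

Each total is $o(1)$, uniformly in $b$. This proves (15), and Lemma 1 completes the proof of Theorem 4. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Take $r=g-1$, and choose a schedule with state space $Q$ by Proposition 2. Theorem 4 and Lemma 3 give groups with $K\cong Q$ arbitrarily close to any maximally cusped group in $\partial B_X$. Those groups are dense by McMullen [Mc].

Suppose some measure in $\mathcal C(\Gamma)$ has an atom at $\xi$. Its restriction to $\Gamma\xi$ is ergodic, and so gives an extreme point $u$ of $K$. By Milman's theorem $u\in K_\infty$, so $u$ satisfies the energy inequality in (3).

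Place $\xi$ at infinity in the upper half-space model. Dominated convergence in the Poisson integral gives $u=(c+o(1))t^2$, with $c>0$, within any bounded distance of a vertical ray. Choose the ray in the convex hull of $\Lambda$, so that its projection avoids the funnel. Since $u\to\infty$ along it, the projection cannot remain in a compact tube. It therefore meets cells at arbitrarily late times.

On embedded balls of fixed radius at those points, $u\asymp t^2$ and the energy of $u$ is $\gtrsim t^4$. This contradicts (3). ∎

**Proof of Corollary B.** Rescaling to total mass 1 is a homeomorphism from $K$ onto the set of probability measures in $\mathcal C(\Gamma)$, and it preserves extreme points.

Every nonempty Polish space is the extreme boundary of a metrizable simplex [Ha], which gives (1). For (2), take Poulsen's simplex [Po], whose extreme points are dense. For (3), use [La, §1.3]: distinct non-atomic ergodic conformal measures give distinct ergodic horospherically invariant Radon measures, and those of conformal dimension 2 are invariant under the frame flow. ∎

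**Proof of Corollary C.** Normalize the groups in $\partial B_X$ so that both their generators and the Riemann maps onto their invariant components $\Omega_0(\Gamma)$ vary continuously. Let $\mathcal P(\Gamma)$ be the set of $2$-conformal probability measures that vanish on $\Omega_0(\Gamma)$.

If $\Gamma_n\to\Gamma$, every compact subset of $\Omega_0(\Gamma)$ eventually lies in $\Omega_0(\Gamma_n)$. So limits of measures in $\mathcal P(\Gamma_n)$ belong to $\mathcal P(\Gamma)$. The diameter of $\mathcal P(\Gamma)$, in a metric for the weak\* topology, is therefore upper semicontinuous. Its zero set is a $G_\delta$, and is dense by Theorem A with $Q$ a point.

The totally degenerate groups are also residual [Be]. For them, $\mathcal P(\Gamma)$ is exactly the set of Patterson–Sullivan probability measures. ∎
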